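\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\OM}{\Omega}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Growth of the Bergman distance]{On the growth of the Bergman distance \\
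on a pseudoconvex domain in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded pseudoconvex domain in $\C^2$, with $\smoo^\infty$-smooth boundary, on
which the Bergman distance from a fixed point is $o(\log(1/\delta))$ along a sequence tending to
the boundary. Here $\delta$ is the Euclidean distance to the boundary. This answers a question
of Diederich and Ohsawa in the negative, in the lowest possible dimension. The proof rests on
kernel estimates for model domains $\{\im w>h\}$ lying over Riemann surfaces of infinite genus,
and on a method for placing large pieces of these surfaces in a smooth pseudoconvex boundary.
\end{abstract}
\maketitle

\section{Statement of Results}\label{S:intro}

Let $\OM\subset\C^N$ be a bounded pseudoconvex domain with smooth boundary. Write $d_\OM$ for its
Bergman distance and $\delta_\OM$ for the Euclidean distance to $\partial\OM$, and fix $p_0\in\OM$.
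Diederich and Ohsawa \cite[p.~182]{DO} asked whether there is always a $c>0$ such that
\begin{equation}\label{E:DO}
d_\OM(p_0,p)\ \geq\ c\log\frac{1}{\delta_\OM(p)}\quad\text{for all $p$ close to $\partial\OM$.}
\end{equation}
The inequality is stated as a conjecture in \cite{Zim}, and it is classical when $N=1$. In this
paper we show that it is false when $N=2$. In our example:
\begin{itemize}
\item[\textbullet] the domain has a plurisubharmonic defining function and is a small
perturbation of a convex domain; and
\item[\textbullet] there are paths towards the boundary along which $\delta_\OM$ is divided, over
and over again, by an {\em arbitrarily large} factor within a {\em bounded} Bergman length.
\end{itemize}
\smallskip

Diederich and Ohsawa proved \eqref{E:DO} with $\log\log(1/\delta_\OM)$ on the right-hand side.
B{\l}ocki \cite{Blo} improved this to $\log(1/\delta_\OM)/\log\log(1/\delta_\OM)$. His bound has
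since been extended to rougher domains by Chen \cite{Che} and by Chen and Xiong \cite{CX}, but it
remains the best one known for general smooth boundaries. The estimate \eqref{E:DO} does hold for domains
of finite type in $\C^2$, by Catlin's work \cite{Cat}, and for convex and $\C$-convex domains
\cite{Blo,Nik}. Zimmer \cite{Zim} showed that, on a smoothly bounded pseudoconvex domain, it
holds for the distance of every complete K\"ahler metric whose Ricci curvature is bounded below.
In the negative direction, the closest earlier work is that of Diederich and Herbort \cite{DH}.
They showed that the Bergman {\em metric} need not be bounded below by $c/\delta_\OM$ in the
normal direction. Failure of this pointwise bound does not, however, contradict \eqref{E:DO}, which
concerns lengths accumulated over all scales.
\smallskip

Our method comes from Bharali's study \cite{Bha} of the infinite-type models $\{\im w>F(z)\}$.
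There, the Bergman kernel is bounded above by inscribing a polydisc. It is bounded below by the test
function $(w+it)^{-2}$, which is carried to the whole domain by a localization principle. We apply
this scheme to the models
\[
\{(\zeta,w)\in S\times\C:\im w>h(\zeta)\},
\]
where $S$ is a Riemann surface and $h$ is harmonic. If $S$ is a long annulus, then a test function
whose pole is {\em far} from the boundary can dominate the kernel over a long range of depths, and
motion through that range is cheap. The difficulty in $\C^2$ is to produce such an annulus. When one
makes a small hole in a flat pseudoconvex boundary, the Levi leaves spiral around the hole instead of
closing up. We shall therefore imitate the annulus by means of repeated spiralling.
\smallskip

Some notation is needed to state this. Let $\D(a;r)$ denote an open disc, $\D_r:=\D(0;r)$, and let
$\B\subset\C^2$ be the ball of radius $3$ about $0$. Fix a smooth convex function $\mu$ on $\R$ that
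vanishes on $(-\infty,1]$, is positive on $(1,\infty)$, and equals $t-2$ for $t\geq3$. Set
\[
\rho_0(z,w):=\mu(|z|^2+|w|^2)-\im w,\qquad p_0:=(0,i/2).
\]
Then $\{\rho_0<0\}\Subset\B$ is a smoothly bounded convex domain. Fix $\eps_0>0$ so small that,
whenever $\|\rho-\rho_0\|_{\smoo^2(\B)}\leq\eps_0$, the function $\rho$ is a defining function of a domain
$\OM_\rho\Subset\B$ that contains $p_0$ and has exterior tangent balls of a fixed radius. Let $\cR$ be
the set of smooth plurisubharmonic functions $\rho\geq\rho_0$ on $\C^2$ that satisfy
$\|\rho-\rho_0\|_{\smoo^2(\B)}<\eps_0$ and are pluriharmonic near some point of $\partial\OM_\rho$.
Note that $\rho_0\in\cR$.

A {\em flat chart} for $\rho$ over an open Riemann surface $\Sigma$ is an injective holomorphic map
$\iota:\Sigma\times\D_\eta\to\B$, for some $\eta>0$, whose image is Runge in $\C^2$ and which satisfies
\[
\rho(\iota(\zeta,w))=-\im w.
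\]
Finally, let $\cL$ be the smallest class of connected open Riemann surfaces that contains $\C$ and is
closed under two operations: passing to a Runge subdomain, and passing from $S$ to
\[
S_f:=\{(\zeta,s)\in S\times\C:e^s=f(\zeta)\},
\]
where $f\not\equiv0$ is holomorphic on $S$ and $S_f$ is connected.

\begin{proposition}\label{P:real}
Let $\rho\in\cR$, let $S\in\cL$, and let $\Sigma\Subset S$ be a Runge domain. For each $k\in\Z_+$ and
$\eps>0$, there is a $\rho'\in\cR$ that has a flat chart over $\Sigma$ and satisfies $\rho'\geq\rho$ and
$\|\rho'-\rho\|_{\smoo^k(\B)}<\eps$.
\end{proposition}

This proposition supplies the boundaries that we need for our main result.

\begin{theorem}\label{T:main}
There exist a bounded pseudoconvex domain $\OM\subset\C^2$ with $\smoo^\infty$-smooth boundary, and
points $p_\nu\in\OM$ with $\delta_\OM(p_\nu)\to0$, such that:
\begin{enumerate}
\item[1)] $\OM$ has a smooth plurisubharmonic defining function, and
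\[
\lim_{\nu\to\infty}\frac{d_\OM(p_0,p_\nu)}{\log(1/\delta_\OM(p_\nu))}=0.
\]
\item[2)] The Ricci curvature of the Bergman metric of $\OM$ is not bounded below. The ratio
of $d_\OM(p_0,p_\nu)$ to the K\"ahler--Einstein distance from $p_0$ to $p_\nu$ tends to $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof gives no rate for the limit in Part~(1). In particular, we do not decide whether
B{\l}ocki's bound is the best possible one in $\C^2$. The example passes at once to every dimension
$N\geq2$; see Remark~\ref{R:higher}.
\end{remark}

Proposition~\ref{P:real} is proved in the next section. Section~\ref{S:prelim} explains the plan of
the main argument and establishes five lemmas. Theorem~\ref{T:main} is proved in Section~\ref{S:main}.

\section{The proof of Proposition~\ref{P:real}}\label{S:real}

Let $\rmax$ be a regularized maximum. This is a smooth convex function on $\R^2$, nondecreasing in each
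variable and with bounded derivatives of every positive order, such that $\rmax(x,y)\geq\max(x,y)$,
with equality when $|x-y|\geq1$.

We first record a way of extending plurisubharmonic functions. Let $B\subset\C^2$ be a pseudoconvex Runge
domain and let $E\subset B$ be compact. The polynomial hull of $E$ lies in $B$. By
\cite[Theorem~2.6.11]{Hor}, there are compact sets $E\subset E'\subset\operatorname{int}E''\subset
E''\subset B$ and a smooth plurisubharmonic $\theta$ on $\C^2$ with $\theta\leq-1$ on $E$ and
$\theta\geq1$ off $E'$. If $\psi\geq0$ is smooth and plurisubharmonic on $B$, and
$Q\geq1+\sup_{E''}\psi$, define
\begin{equation}\label{E:ext}
\mathscr{E}_Q\psi:=\begin{cases}\rmax(\psi,Q\theta)&\text{on $E''$},\\
Q\theta&\text{off $E'$}.\end{cases}
\end{equation}
This is a smooth nonnegative plurisubharmonic function on $\C^2$. It equals $\psi$ on $E$, is at least
$\psi$ on $E''$, and is at least $Q$ off $E'$.
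\smallskip

Call $S$ {\em attainable} if the proposition holds for $S$ and all $\rho,\Sigma,k,\eps$. We must show
that $\C$ is attainable and that both operations defining $\cL$ preserve attainability.

On a small ball about a suitable point of $\partial\OM_\rho$, there are holomorphic coordinates $(z',w')$,
centered at that point, in which $\rho=-\im w'$. For small $\eta$, the set $\{|z'|<\eta,\,|w'|<\eta\}$ is
Runge in the ball, hence in $\C^2$. Every bounded Runge domain in $\C$ can be scaled to a Runge subdomain of
$\D_\eta$. Thus $\C$ is attainable. A Runge subdomain of an attainable surface is attainable, because the
Runge property is transitive.

Now suppose that $S$ is attainable, and let $\Sigma'\Subset S_f$ be a Runge domain. The projection $E_0$ of
$\overline{\Sigma'}$ to $S$ is a compact set on which $f\neq0$. Choose a Runge domain $\Sigma\Subset S$
containing $E_0$. After a small upward perturbation, we may assume that $\rho$ has a flat chart
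$\iota:\Sigma\times\D_\eta\to B$. Choose $m$ with $m+\log|f|\geq1$ on $E_0$. Apply \eqref{E:ext} to
$\psi:=\rmax(m+\log|f|,0)$ and $E:=\iota(E_0\times\overline{\D}_{\eta/2})$, and call the result $\Psi$.
For small $\tau>0$, put $\rho':=\rho+\tau\Psi$ and
\[
\iota'((\zeta,s),w'):=\iota\big(\zeta,\,w'+i\tau(s+m)\big),\qquad ((\zeta,s),w')\in\Sigma'\times\D_\tau .
\]
The image of $\iota'$ lies in $E$ when $\tau$ is small. Since $\re s=\log|f(\zeta)|$, we have
$\rho'\circ\iota'=-\im w'$.

It remains to check injectivity and the Runge property. The map
$((\zeta,s),w')\mapsto(\zeta,w'+i\tau(s+m))$ is injective on all of $S_f\times\D_\tau$, because two values
of $s$ over the same $\zeta$ differ by a multiple of $2\pi i$. Its image is
\[
\{(\zeta,w)\in S\times\C: e^mf(\zeta)e^{iw/\tau}\in\exp(i\D_1)\}.
\]
This is the preimage of a simply connected planar domain under a holomorphic function, so it is Runge in
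$S\times\C$. Also, $\Sigma'\times\D_\tau$ is Runge in $S_f\times\D_\tau$. Hence the image of
$\Sigma'\times\D_\tau$ is Runge in $S\times\C$, and therefore in $\Sigma\times\D_\eta$. Since $B$ is Runge in
$\C^2$, so is the image of $\iota'$. Thus $\iota'$ is a flat chart, and $\rho'$ has all the required
properties for small $\tau$. \qed

\section{Preliminary remarks and lemmas}\label{S:prelim}

For a domain $G\subset\C^2$, write $K_G(p)$ for the Bergman kernel on the diagonal, and put
\[
M_G(p;\xi):=\sup\{|\xi f(p)|^2: f\in\mathcal{O}(G),\ \|f\|_{L^2}\leq1,\ f(p)=0\}.
\]
The Bergman metric is $\beta_G=(M_G/K_G)^{1/2}$. On a complex surface we use the same definitions for
holomorphic $2$-forms, written in local coordinates. For a disconnected open set we use the component
containing $p$. Both $K$ and $M$ decrease as the domain grows, and they are multiplied by the same factor
under a change of coordinates. Thus, if $Y'\subset G$ and $K_G(p)\geq cK_Y(p)$, then
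\begin{equation}\label{E:squeeze}
\beta_G(p;\xi)^2\leq\frac{M_{Y'}(p;\xi)}{c\,K_Y(p)}.
\end{equation}
All our length estimates come from this inequality. The argument has three parts.
\begin{itemize}
\item[{\em i)}] We find surfaces in $\cL$ whose square-integrable holomorphic forms approximate those of a
planar domain with a very small hole.
\item[{\em ii)}] In a model domain over such a surface, we find a path of bounded length along which the
depth is divided by a large number $L$.
\item[{\em iii)}] We place $J$ copies of the model along one leaf, at successive scales. We then transfer
the estimates to the whole domain, with constants that are independent of $L$ and $J$.
\end{itemize}
Part~(i) uses Schottky uniformization and the classical removability of small linear sets for functions
with finite Dirichlet integral; see \cite{AB}. For the behaviour of Bergman metrics under coverings that are
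not Galois, compare the appendix to \cite{McM}. In this section, the constants implied by $\lesssim$ and
$\gtrsim$ are absolute.
\smallskip

Recall that an open Riemann surface is {\em parabolic} if, for each compact set, there are compactly supported
Lipschitz functions $0\leq\phi\leq1$ that equal $1$ on that set and have arbitrarily small Dirichlet integral.
Given a nonseparating simple closed curve $c$ on $S$, we can cut along $c$ and glue $\Z$ copies of the result in a
chain. We call this {\em opening} $c$. Every lift of $c$ separates the new surface.

Opening a curve preserves membership in $\cL$. Indeed, $H^1(S,\mathcal{O})=0$, so every connected infinite cyclic
covering of $S$ is $S_f$ for some nowhere-vanishing $f$. It also preserves parabolicity. To see this, take a smooth
function $\nu$ on the covering that increases by $1$ under the deck generator, with $d\nu$ lifted from a compactly
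supported form. Let $\chi_m$ be the piecewise linear function equal to $1$ on $[-m,m]$ and to $0$ off $[-2m,2m]$.
The Dirichlet integral of $\chi_m(\nu)\phi$ is at most a constant times $1/m+m\int_S|d\phi|^2$. We choose first $m$
and then $\phi$.
\smallskip

Our starting surface is $S_*:=\{(z,s):e^s=z^2-1\}\in\cL$. The function $s/4\pi i$ exhibits $S_*$ as the two-sheeted
covering of $\C$ branched at the points $k\pm\frac14$, $k\in\Z$. So $S_*$ is parabolic, and it is the double of the
plane across the slits $[k-\frac14,k+\frac14]$. Consider the quadrilateral
\[
\{v:0<\re v<\tfrac12,\ \im v>0,\ |v|>r\}\quad\text{with vertices } ir,\ r,\ \tfrac12,\ \infty.
\]
Its modulus takes every positive value as $r$ ranges over $(0,\frac12)$. We fix $r$ so that it is conformally
equivalent to the half-strip $\{0<\re v<\frac12,\ \im v>0\}$ with vertices $0,\frac14,\frac12,\infty$. By repeated
reflection, $S_*$ is the double of
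\[
P:=\C\setminus\bigcup_{k\in\Z}\D(k;r)
\]
across its boundary circles.

Let $\mathsf{G}$ be the group generated by the inversions $\varsigma_k$ in these circles, and let $\mathsf{G}^+$ be its
subgroup of even words. We call the sets $\gamma(P)$, $\gamma\in\mathsf{G}$, {\em tiles}, and we call their boundary circles
{\em tile circles}. The tiles form a locally finite tiling of an open set $\widehat{S}\subset\mathbb{P}^1$. Their adjacency graph
is a tree $\mathscr{T}$, on whose vertices and edges $\mathsf{G}^+$ acts freely, and $\widehat{S}/\mathsf{G}^+=S_*$. Put
$\Lambda:=\mathbb{P}^1\setminus\widehat{S}$.

\begin{lemma}\label{L:schottky}
The set $\Lambda$ is a compact subset of $\R\cup\{\infty\}$ of length zero. If $X\subset\widehat{S}$ is compact, connected and
smoothly bounded, then a neighbourhood of $X$ embeds conformally in a parabolic surface $S\in\cL$ in such a way that:
\begin{enumerate}
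\item[a)] each boundary curve of $X$ separates $S$; and
\item[b)] each tile circle contained in $X$ divides $S$ into two noncompact pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
A disc of generation $n$ is a disc $\gamma(\D(k;r))$, where $\gamma=\varsigma_{k_1}\cdots\varsigma_{k_{n-1}}$ is a reduced word and
$k_{n-1}\neq k$. All these discs are centered on $\R$. The pole of $\gamma$ is either $\infty$ or a point of $\D(k_{n-1};r)$. Hence $|\gamma'|$ varies
on $\D(k;r)$ by at most the factor $(1-2r)^{-2}$. It follows that the tile $\gamma\varsigma_k(P)$ covers a definite fraction of the
real diameter of the disc. So the sum of the diameters of the discs of generation $n$ inside any $\D(k_1;r)$ tends to $0$. A point
of $\Lambda$ either belongs to the countable orbit of $\infty$ or lies in a disc of every generation. This proves the first assertion.

The set $X$ lies in the interior of the union of the tiles of a finite subtree $\mathscr{T}_0$. Suppose that, by opening finitely many
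curves, we have passed from $S_*$ to $\widehat{S}/\mathsf{H}$ for a subgroup $\mathsf{H}\subset\mathsf{G}^+$. If $\mathscr{T}_0$ does not
inject into $\mathscr{T}/\mathsf{H}$, choose two distinct vertices of $\mathscr{T}_0$ with the same image and at minimal distance. The path
between them maps to a simple cycle. An edge of this cycle corresponds to a nonseparating circle in $\widehat{S}/\mathsf{H}$. Opening that
circle gives $\widehat{S}/\mathsf{H}'$, with $\mathsf{H}'\subset\mathsf{H}$, and the two vertices now have different images. After finitely
many steps $\mathscr{T}_0$ injects, and so a neighbourhood of $X$ embeds.

Next, if a boundary curve $c$ of $X$ does not separate, we open it. A neighbourhood of $X$ lifts to the new surface, and the corresponding lift of $c$ separates.
A piece that was already cut off by another boundary curve is disjoint from $c$, so it lifts as well and is still cut off. Repeating this gives (a).

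As $X$ is planar, (a) implies that every simple closed curve in $X$ separates $S$. A tile circle projects homeomorphically onto a nonseparating
curve in $S_*$. It is therefore not null-homologous in $S$, which gives (b).
\end{proof}

We shall use the following consequence of $\Lambda$ being a linear set of length zero:
\begin{itemize}
\item[$(*)$] A function that is smooth off $\Lambda$ in a disc, and has square-integrable gradient, is locally in $W^{1,2}$ in that disc.
\end{itemize}
Indeed, the function is square-integrable by the Poincar\'e inequality on each side of $\R$, and almost every horizontal and vertical line misses $\Lambda$.
\smallskip

Fix $R\in(\frac12,1-r)$. Call a large number $L$ {\em admissible} if $\pm e^{-L}\notin\Lambda$. There are arbitrarily large admissible numbers. For such an $L$, set
\begin{gather*}
D:=\big(\D(0;R)\cup\D(1;R)\big)\setminus\big(\overline{\D(0;e^{-L})}\cup\overline{\D(1;r)}\big),\\
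A:=\{e^{-L}<|v|<R\}\subset D,\qquad D_*:=\{v\in D:|v|>r\}.
\end{gather*}
Neither $\partial D$ nor $D_*$ meets $\Lambda$, and $D_*$ does not depend on $L$. Put $b:=i/2$. Fix a smooth loop $\ell\subset D_*$, based at $b$, that winds once
around $1$. Fix $d>0$ so that $\D(\zeta;2d)\subset D_*$ for all $\zeta\in\ell$.

Cover $\Lambda$ by finitely many open discs in $\mathbb{P}^1$ that are symmetric about $\R$, meet $\Lambda$, and have disjoint closures, and whose spherical diameters have sum less
than $1/n$. Let $X_n$ be the complement of these discs, and let $S_n\supset X_n$ be given by Lemma~\ref{L:schottky}. Thus $S_n$ is obtained from $\mathbb{P}^1$ by replacing each disc
by a bordered surface, which we call an {\em end}. For large $n$, let $W_n\subset S_n$ be the union of $X_n\cap D$ and the ends attached inside $D$. Define $A_n\subset W_n$
in the same way from $A$. All the ends of $W_n$ are attached inside $\{|v|<r\}$, so $D_*\subset W_n$. Each compact subset of $D\setminus\Lambda$ lies in $W_n$ for large $n$,
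and there we use $v$ as a coordinate.

Each of the three components of $\mathbb{P}^1\setminus D$ contains a tile circle. By Lemma~\ref{L:schottky}(b), the three components of $S_n\setminus W_n$ are noncompact for large $n$.
By the Behnke--Stein theorem, $W_n$ is Runge in $S_n$. Hence $W_n\in\cL$.

\begin{lemma}\label{L:harm}
Let $u$ be harmonic near $\overline{D}$. There are harmonic functions $u_n$ on $W_n$, with values between $\min_{\partial D}u$ and $\max_{\partial D}u$, such that
$u_n\to u$ locally uniformly on $D\setminus\Lambda$ and
\[
\int_{W_n}|du_n|^2\longrightarrow\int_D|du|^2 .
\]
\end{lemma}

\begin{proof}
Let $u_n$ minimize the Dirichlet integral on $W_n$ among the functions with trace $u$ on $\partial D$. No condition is imposed at infinity in the ends. Then $u_n$ is harmonic, and
the stated bounds follow by truncation.

Let $I_n$ be the union of the real diameters of the removed discs that lie in $D$, and let $\lambda_n\to0$ be its length. Define
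\[
\Pi_n(x+iy):=\int_0^x\mathbf{1}_{\R\setminus I_n}(t)\,dt+i\int_0^y\mathbf{1}_{\{|t|>\lambda_n\}}\,dt .
\]
This map is $1$-Lipschitz and is constant on each of those discs. It tends to the identity uniformly, and its differential tends to the identity in measure on bounded sets. Take
$\chi\in\smoo_c^\infty(D)$ equal to $1$ near $\Lambda\cap D$. The functions $(\chi u)\circ\Pi_n+(1-\chi)u$ tend to $u$ in $W^{1,2}(D)$. For large $n$ they are constant on the removed discs,
so they extend by constants to the ends. Using them as competitors, we get $\limsup\int_{W_n}|du_n|^2\leq\int_D|du|^2$.

Any locally uniform limit of a subsequence of $(u_n)$ on $D\setminus\Lambda$ has trace $u$ on $\partial D$, and has Dirichlet integral at most $\int_D|du|^2$. By $(*)$ it belongs to $W^{1,2}(D)$.
By the Dirichlet principle it equals $u$. Fatou's lemma now gives the convergence of the integrals.
\end{proof}

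Let $h_n$ and $x_n$ be the functions that this lemma associates to $\log|v|$ and $\re v$. Then $-L\leq h_n<1$, and $-1<h_n(b)<0$ for large $n$. Our model domain is
\[
Y_n:=\{(\zeta,w)\in A_n\times\C:\im w>h_n(\zeta)\}.
\]
Put $y_0:=h_n(b)+2L$ and $y_1:=h_n(b)+2$. Let $\Gamma_n$ be the polygonal path
\[
(b,iy_0)\ \longrightarrow\ (iL^{-3/2},iy_0)\ \longrightarrow\ (iL^{-3/2},iy_1)\ \longrightarrow\ (b,iy_1).
\]
It lies in the compact set $\mathscr{K}:=i[L^{-3/2},\frac12]\times i[1,2L]\subset Y_n$. The depth $\im w-h_n$ is $2L$ at its start and $2$ at its end.

\begin{lemma}\label{L:model}
There is an absolute constant $C_0$ with the following property. For each large admissible $L$, there are an integer $n$ and a domain $Y'$ with
$\mathscr{K}\subset Y'\Subset Y_n$ such that
\[
\int\left(\frac{M_{Y'}(\Gamma_n(t);\Gamma_n'(t))}{K_{Y_n}(\Gamma_n(t))}\right)^{1/2}dt\ \leq\ C_0 .
\]
\end{lemma}

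\begin{proof}
We write points of $\mathscr{K}$ as $(v,iy)$. We first show that, for large $n$,
\begin{equation}\label{E:lower}
K_{Y_n}(v,iy)^{1/2}\ \gtrsim\ \frac{1}{L^{3/2}|v|}+\frac1y\quad\text{on }\mathscr{K}.
\end{equation}
For the first term we use the test form $(w+2iL)^{-2}\,\partial h_n\wedge dw$. We have $h_n\geq-L$, and $\int_{W_n}|dh_n|^2\lesssim L$ for large $n$. So the squared norm of this form is
$\lesssim L\cdot L^{-2}$. Its coefficient at $(v,iy)$ has modulus $\gtrsim L^{-2}|v|^{-1}$. This gives the first term.

For the second term, let $\phi(w):=\big((e^{iw/4}-1)/w\big)^2$, and write $s_-:=\max(-s,0)$. Then $|\phi(w)|\lesssim e^{(\im w)_-/2}(1+|w|^2)^{-1}$. Hence, for $y\geq1$,
\[
\int_{\im w>s}|\phi(w/y)|^2\,dA(w)\ \lesssim\ y^2e^{s_-}.
\]
The form $\phi(w/y)\,\partial x_n\wedge dw$ therefore has squared norm $\lesssim y^2\int_{W_n}|dx_n|^2e^{(h_n)_-}$. By Lemma~\ref{L:harm}, the Dirichlet integral of $x_n$ outside a large compact subset of
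$D\setminus\Lambda$ is uniformly small. Since $e^{(h_n)_-}\leq e^L$, the last integral tends to $\int_D\max(1,|v|^{-1})\,dA\lesssim1$. The coefficient of the form at $(v,iy)$ has modulus $\gtrsim1$. This proves
\eqref{E:lower}.
\smallskip

Next we show that, for large $n$, every holomorphic form $f\,dv\wedge dw$ of norm at most $1$ on $Y_n$ satisfies
\begin{equation}\label{E:upper}
|\partial_vf|\lesssim\frac{1}{L^{3/2}|v|^2}+\frac1y,\qquad
|\partial_v(vf)|\lesssim\frac1y,\qquad
|\partial_wf|\lesssim\frac{1}{L^{5/2}|v|}+\frac1{y^2}
\end{equation}
on $\mathscr{K}$.

Consider first the domain $Y_\infty:=\{(v,w)\in A\times\C:\im w>\log|v|\}$ in place of $Y_n$. Write $f=f_0(w)/v+f^\sharp(v,w)$, where $f_0$ is the Laurent coefficient of $1/v$. If $\im w>-L/2$,
the slice of $Y_\infty$ contains the annulus $\{e^{-L}<|v|<e^{-L/2}\}$. Orthogonality of the Laurent terms gives $\pi L\int_{\im w>-L/2}|f_0|^2\leq1$. By the Cauchy estimates,
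\[
|f_0(iy)|\lesssim L^{-3/2},\qquad |f_0'(iy)|\lesssim L^{-5/2}.
\]
If $\im w>0$, the slice is all of $A$. For $k\geq1$ we have
\[
\|v^{k-1}\|^2_{L^2(A)}\gtrsim R^{2k}/k,\qquad \|v^{-k-1}\|^2_{L^2(A)}\gtrsim e^{2kL}/k .
\]
Summing the Laurent series, we find that $|f^\sharp|+|\partial_vf^\sharp|\lesssim\|f(\cdot,w)\|_{L^2(A)}$ for $e^{-L/3}\leq|v|\leq\frac12$. This range contains $L^{-3/2}\leq|v|\leq\frac12$ when $L$ is large.
The Cauchy estimates on $\D(iy;y)$ now give $|f^\sharp|+|\partial_vf^\sharp|\lesssim1/y$ and $|\partial_wf^\sharp|\lesssim1/y^2$ on $\mathscr{K}$. So \eqref{E:upper} holds for $Y_\infty$.

Suppose that \eqref{E:upper}, with twice the constant just obtained, fails on $Y_n$ for infinitely many $n$. A subsequence of the offending forms converges locally uniformly on
$Y_\infty\setminus(\Lambda\times\C)$ to a form $f\,dv\wedge dw$ of norm at most $1$. To reach a contradiction, it suffices to show that $f$ extends holomorphically to $Y_\infty$.

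For $\im w>1$, the $w$-slice of a square-integrable holomorphic $2$-form on $Y_n$ is a square-integrable holomorphic $1$-form $\alpha$ on $A_n$. Let $N$ be an end of $A_n$. If $\phi_0$ is compactly
supported in $S_n$ and equals $1$ on $\partial N$, then Stokes' theorem gives
\[
\Big|\int_{\partial N}\alpha\Big|=\Big|\int_Nd\phi_0\wedge\alpha\Big|\lesssim\|d\phi_0\|\,\|\alpha\| .
\]
As $S_n$ is parabolic, $\int_{\partial N}\alpha=0$.

Now let $\Delta\Subset A$ be a disc whose boundary misses $\Lambda$, and let $c$ be a closed curve in $\Delta\setminus\Lambda$. For large $n$, $c$ is homologous in $X_n\cap\Delta$ to an integer combination of
boundaries of ends. Hence $\int_cf(v,w)\,dv=0$ for $\im w>1$. By analytic continuation, the same is true for $\im w>\sup_\Delta\log|v|$. For each such $w$, the function $f(\cdot,w)$ therefore has a primitive on
$\Delta\setminus\Lambda$ with finite Dirichlet integral. By $(*)$ and Weyl's lemma, this primitive is holomorphic on $\Delta$. The Cauchy integral over $\partial\Delta$ shows that the extension of $f$ is holomorphic
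in both variables. This proves \eqref{E:upper}.
\smallskip

Fix a large $n$. By Montel's theorem, \eqref{E:upper} remains true, with the constant doubled again, for forms of norm at most $1$ on a sufficiently large domain $Y'\Subset Y_n$. If $f$ vanishes at a point, then
$\partial_v(vf)=v\,\partial_vf$ there. Thus, with $\lambda:=yL^{-3/2}$, the estimates \eqref{E:lower} and \eqref{E:upper} give
\[
\left(\frac{M_{Y'}(\,\cdot\,;\partial_v)}{K_{Y_n}}\right)^{1/2}\lesssim
\frac{\min(1+\lambda|v|^{-2},\,|v|^{-1})}{1+\lambda|v|^{-1}}\leq
\begin{cases}1+\lambda|v|^{-2},&|v|\geq\lambda,\\ 1/\lambda,&|v|\leq\lambda.\end{cases}
\]
The integral of the right-hand side over $0<|v|<\frac12$ is at most $3$. This handles the first and third segments of $\Gamma_n$. On the second segment $|v|=L^{-3/2}$, so $K_{Y_n}\gtrsim1$ and
$M_{Y'}(\,\cdot\,;\partial_w)^{1/2}\lesssim L^{-1}+y^{-2}$. The integral of this over $1\leq y\leq2L$ is also bounded.
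\end{proof}

The remaining two lemmas are used for localization. The first is used together with an inequality of Herbort \cite{Her} and B{\l}ocki \cite{Blo}, which we need in the following form.
\begin{itemize}
\item[$(**)$] {\em Let $G\subset\C^2$ be bounded and pseudoconvex, and let $\sigma<0$ be plurisubharmonic on $G$, with $\sigma\leq\log|\cdot-p|+O(1)$ near $p\in G$. For each $a>0$ we have
$K_G(p)\geq c(a)K_{\{\sigma<-a\}}(p)$, where $c(a)>0$ depends only on $a$.}
\end{itemize}
(It follows from H\"ormander's estimate with the weight $4\sigma+e^\sigma$ and a cut-off that is a function of $\sigma$.)

\begin{lemma}\label{L:pole}
There is an absolute constant $a$ with the following property. Suppose that either $\zeta_0\in i[L^{-3/2},\frac12]$ and $V=A_n$, or $\zeta_0\in\ell$ and $V=\D(\zeta_0;d)$. Then there is a negative subharmonic function
$\sigma$ on $W_n$ such that $\sigma=\log|v-\zeta_0|+O(1)$ near $\zeta_0$ and $\sigma\geq-a$ off $V$.
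\end{lemma}

\begin{proof}
Let $\varphi$ equal $|v|^2$ on $D_*$ and $r^2$ on the rest of $W_n$. It is subharmonic, $0<\varphi<4$, and $\Delta\varphi=4$ on $D_*$. Let $G_V<0$ be the Green function of $V$ with pole $\zeta_0$.

Suppose that $V=A_n$. The flux of $G_V$ through $|v|=R$ is at most $2\pi$. So its mean on the circle $|v|=t$ is at least $-\log(R/t)$ for $\frac12<t<R$. Fix $\frac12<R_1<R_2<R$. By Harnack's inequality, $G_V$ and its
gradient are bounded by an absolute constant on $\{R_1\leq|v|\leq R_2\}$. Let $\chi$ be a fixed radial cut-off that passes from $1$ to $0$ on this annulus. Extend it by $1$ to the inner part of $A_n$, including the ends, and by $0$ elsewhere.
Then $|\Delta(\chi G_V)|\lesssim1$ on the annulus. Hence $\sigma:=\chi G_V+\frac a4(\varphi-4)$ has the required properties for a large absolute constant $a$. When $V$ is a disc, $G_V=\log(|v-\zeta_0|/d)$, and the same formula works.
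\end{proof}

\begin{lemma}\label{L:loc}
There is an absolute constant $J_0$ with the following property. Let $J\geq J_0$ and $\kappa>0$. Let $\rho_1$ and $\Xi\geq0$ be smooth plurisubharmonic functions on $\C^2$, with $|\nabla\Xi|\leq J^4$ on $\B$. Suppose that
$G:=\{\rho_1+\kappa\Xi<0\}\subset\B$, and that $\rho_1=-\im\omega$ on $U:=\{\Xi<3\}$ for some holomorphic function $\omega$. If $p\in G$, $\Xi(p)\leq\frac12$ and $\im\omega(p)\leq\kappa/J$, then
\[
K_G(p)\geq(2e)^{-2}K_{G\cap U}(p).
\]
\end{lemma}

\begin{proof}
Let $f$ be holomorphic on $G\cap U$ and have norm $1$. Put
\[
q:=e^{iJ\omega/\kappa},\qquad \varphi:=(J/\kappa)(2\rho_1+\kappa\Xi).
\]
The function $\varphi$ is plurisubharmonic, and it is negative on $G$. On $G\cap U$ we have $|q|\leq1$ and $|q|^2e^{-\varphi}=e^{-J\Xi}$. Also, $|q(p)|\geq1/e$.

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On the support of the form $fq\,\dbar(\chi\circ\Xi)$ we have $\Xi\geq1$, and hence $|Z-p|\geq J^{-4}/2$. H\"ormander's theorem, with the weight
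$\varphi+4\log|Z-p|$, gives a solution of $\dbar u=fq\,\dbar(\chi\circ\Xi)$ on $G$ with
\[
\int_G|u|^2|Z-p|^{-4}\leq\int_G|u|^2e^{-\varphi}|Z-p|^{-4}\lesssim J^{24}e^{-J}.
\]
Therefore $u(p)=0$, and $\|u\|\leq1$ if $J$ is large. The holomorphic function $(\chi\circ\Xi)fq-u$ has norm at most $2$ on $G$, and its modulus at $p$ is at least $|f(p)|/e$.
\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

The theorem will follow by iterating the next statement.
\smallskip

\noindent{\bf Claim.} {\em There is an absolute constant $C_1$ with the following property. Given $\rho\in\cR$, a large admissible $L$, an integer $k\geq2$ and $\eps>0$, there are $\rho'\in\cR$ and $p\in\OM':=\OM_{\rho'}$ such that
$\rho'\geq\rho$, $\|\rho'-\rho\|_{\smoo^k(\B)}<\eps$, $\delta_{\OM'}(p)<\eps$, and}
\begin{equation}\label{E:claim}
d_{\OM'}(p_0,p)\ \leq\ \frac{C_1}{\log L}\,\log\frac1{\delta_{\OM'}(p)}.
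\end{equation}

Choose $n$ and $Y'$ by Lemma~\ref{L:model}, and write $W,h,Y,\Gamma$ for $W_n,h_n,Y_n,\Gamma_n$. Choose domains $\Sigma_0\Subset\Sigma\Subset\Sigma^*\Subset W$ such that $\Sigma$ is Runge, and $\Sigma_0$ contains the projection of
$\overline{Y'}$ and all the discs $\overline{\D(\zeta;d)}$, $\zeta\in\ell$. By Proposition~\ref{P:real}, we may assume that $\rho$ has a flat chart $\iota:\Sigma\times\D_\eta\to B$. We identify $B$ with $\Sigma\times\D_\eta$.

The last parameter to be chosen is a large integer $J$. From now on, $C$ and $O(\cdot)$ stand for bounds that may depend on everything {\em except} $J$. Constants with subscripts are absolute.
\medskip

\noindent{\em Step 1. A chain of copies of the model.}
Cut $W$ along the interval $(1+r,1+R)$ and glue $\Z$ copies of the result in a chain. This gives a covering $\pi:\wt W\to W$ with deck generator $T$. The surface $A_n$ has disjoint lifts $A^j=T^jA^0$. We choose $T$ so that, if $b_j\in A^j$
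lies over $b$, then the lift of $\ell$ from $b_j$ ends at $b_{j+1}$. A tilde will denote the preimage under $\pi$.

Since the covering has the form $W_f$, there is a holomorphic $g$ on $\wt W$ with $g\circ T=g+1$. The function $\im g$ descends to $W$. After adding a constant to $g$, we may assume that $\im g\geq0$ on $\Sigma$.

We need a bounded harmonic function $H$ on $\wt\Sigma$ such that
\begin{equation}\label{E:H}
H=h-\re u\ \text{ on }A^0\cap\wt\Sigma,\qquad H=-\re u\ \text{ on }A^j\cap\wt\Sigma\quad(j\neq0),
\end{equation}
where $u$ is bounded on $\wt\Sigma$ and holomorphic on each of these sets. To construct it, note that $h$ is the real part of a holomorphic function $h^c$ on the simply connected sector $\{v\in D:|\arg(v-1)|<\pi/4\}$. This sector contains the cut
and misses $A_n$. Take a smooth function $\chi$ on $\wt W$ that equals $1$ on $A^0$, vanishes on all the other $A^j$, and varies only in the two lifts of the sector adjacent to $A^0$, as a function of $\arg(v-1)$.

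By \cite{GN}, $W$ carries a holomorphic function without critical points, so $\wt{\Sigma^*}$ is a Riemann domain over a bounded subset of $\C$. H\"ormander's theorem gives a solution $u\in L^2(\wt{\Sigma^*})$ of $\dbar u=h^c\,\dbar\chi$. The function $u$ is smooth,
and it is holomorphic outside finitely many sheets. By the sub-mean value inequality it is bounded on $\wt\Sigma$. The function $H:=\chi h-\re u$ is harmonic, since it equals $\re(\chi h^c-u)$ where $\chi$ varies. It satisfies \eqref{E:H}.

Now define, on $\wt\Sigma$,
\[
F:=J^{-2}\sum_{j=1}^JL^{-j}\Big(H\circ T^{-j}+\sup_{\wt\Sigma}|H|\Big).
\]
This function is harmonic and $0\leq F\leq CJ^{-2}$. Its derivatives are also $O(J^{-2})$ over each compact subset of $\Sigma$. Put $\kappa:=J^{-3k-3}$ and $t_j:=\kappa J^{-2}L^{-j}$. By \eqref{E:H}, for $1\leq j\leq J$,
\begin{equation}\label{E:gauge}
\kappa F=t_jh+\im\gamma_j\quad\text{on }A^j\cap\wt\Sigma,
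\end{equation}
where $\gamma_j$ is holomorphic and $|\gamma_j|\leq C\kappa J^{-2}$.
\medskip

\noindent{\em Step 2. The perturbation.}
Let $E:=\overline{\Sigma}_0\times\overline{\D}_{\eta/2}$, and let $E',E'',\theta$ be as in \eqref{E:ext}. Applying the same extension device to the compact set $E''$, we obtain a smooth plurisubharmonic $\Psi\geq0$ on $\C^2$ that equals $\im g$ on $E''$. Put
$\rho_1:=\rho+J^{-2}\Psi$.

The function $\Phi:=\exp\big(2\pi i(J^2w-g)\big)$ is well defined and holomorphic on $B$. On the set $B_1:=\{|\Phi-1|<1\}$, put $\omega:=(2\pi iJ^2)^{-1}\operatorname{Log}\Phi$. For each $(\zeta,w)\in B_1$ there is exactly one $\wt\zeta$ over $\zeta$ with
\[
w=J^{-2}g(\wt\zeta)+\omega .
\]
The map $(\wt\zeta,\omega):B_1\to\wt\Sigma\times\C$ is holomorphic and injective, and we use it as a system of coordinates. On $B_1\cap E''$ we have $\rho_1=-\im\omega$.

For large $J$ we have $0\leq F\leq\frac12$. So the formula
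\[
\psi:=\begin{cases}\rmax\big(F(\wt\zeta),\,6+\log|\Phi-1|\big)&\text{on }B_1,\\
6+\log|\Phi-1|&\text{where }|\Phi-1|>\frac12\end{cases}
\]
defines a smooth plurisubharmonic function $\psi\geq0$ on $B$. It equals $F(\wt\zeta)$ where $|\Phi-1|\leq e^{-7}$, and it exceeds $5$ off $B_1$. On $E''$ we have $\psi\leq CJ^2$, and the derivatives of $\psi$ of order $l\geq1$ are $O(J^{2l})$. Define
\[
\Xi:=\mathscr{E}_{J^3}\psi,\qquad \rho':=\rho_1+\kappa\Xi .
\]
By the chain rule, $\|\Xi\|_{\smoo^l(\B)}=O(J^{3l})$ for each $l\geq1$. Hence
\begin{equation}\label{E:small}
\|\kappa\Xi\|_{\smoo^k(\B)}=O(J^{-3}),\qquad\|\rho'-\rho\|_{\smoo^k(\B)}=O(J^{-2}).
\end{equation}

Two properties of this construction will be used. First, the set $U:=\{\Xi<3\}$ lies in $B_1\cap E'$, and $\Xi\geq F(\wt\zeta)$ on it. Therefore
\begin{equation}\label{E:outer}
\im\omega>\kappa F(\wt\zeta)\quad\text{on }\OM'\cap U .
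\end{equation}
Second, let $c_0:=10^{-4}$. For large $J$, the coordinate region
\[
\mathscr{F}:=\{(\wt\zeta,\omega):\wt\zeta\in\wt\Sigma_0,\ |g(\wt\zeta)|<J^{3/2},\ |\omega|<c_0J^{-2}\}
\]
lies in $E\cap\{|\Phi-1|\leq e^{-7}\}$. Therefore
\begin{equation}\label{E:inner}
\Xi=F(\wt\zeta)\quad\text{and}\quad\rho'=\kappa F(\wt\zeta)-\im\omega\quad\text{on }\mathscr{F}.
\end{equation}
In particular, $\rho'$ is pluriharmonic near some boundary points of $\OM'$, and $\rho'\in\cR$ for large $J$. We call $-\rho'$ the {\em depth}.
\medskip

\noindent{\em Step 3. A lower bound for the kernel.}
Let $p=(\wt\zeta_0,\omega_0)\in\OM'\cap\mathscr{F}$ satisfy $\im\omega_0\leq\kappa/J$. Suppose that $\zeta_0=\pi(\wt\zeta_0)$ and $V$ are as in Lemma~\ref{L:pole}. Let $V'$ be the lift of $V$ that contains $\wt\zeta_0$, and put
\[
Z_p:=\{(\wt\zeta,\omega):\wt\zeta\in V'\cap\wt\Sigma,\ \im\omega>\kappa F(\wt\zeta)\}.
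\]
For large $J$, Lemma~\ref{L:loc} gives $K_{\OM'}(p)\geq(2e)^{-2}K_{\OM'\cap U}(p)$. Apply $(**)$ on $\OM'\cap U$ to the function $\sigma(\zeta)$ of Lemma~\ref{L:pole}. The lifts of $V$ are disjoint. So, by \eqref{E:outer}, the component of $\{\sigma<-a\}$
containing $p$ lies in $Z_p$. We conclude that
\begin{equation}\label{E:transfer}
K_{\OM'}(p)\geq c_1K_{Z_p}(p),
\end{equation}
where $c_1>0$ is absolute.
\medskip

\noindent{\em Step 4. Travelling along the chain.}
Let $q_1\in\mathscr{F}$ be the point over $b_1$ with $\re\omega=0$ and depth $2Lt_1$. Suppose that $j<J$ and that we have reached a point $q_j$ over $b_j$ of depth $2Lt_j$. We continue in two legs.

For the first leg, identify $A_n$ with $A^j$ and consider the map
\[
(\zeta,w)\longmapsto(\wt\zeta,\omega)=\big(\zeta,\ \gamma_j(\zeta)+x+t_jw\big).
\]
By \eqref{E:gauge}, it transforms $\im\omega-\kappa F$ into $t_j(\im w-h)$. Choose $x\in\R$ so that the initial point of $\Gamma$ goes to $q_j$, and follow the image of $\Gamma$. By \eqref{E:inner}, the map embeds $Y'$ in $\OM'$. Its inverse embeds $Z_p$ in $Y$ for
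each point $p$ of this leg. By \eqref{E:squeeze}, \eqref{E:transfer} and Lemma~\ref{L:model}, the leg has Bergman length at most $c_1^{-1/2}C_0$. It ends over $b_j$ at depth $t:=2t_j=2Lt_{j+1}$.

For the second leg, continue along the lift of $\ell$ a holomorphic germ $\gamma$ with $\im\gamma=\kappa F$. Choose its additive real constant so that the path $\omega=\gamma(\wt\zeta)+it$ begins where the first leg ends, and follow this path to a point $q_{j+1}$ over $b_{j+1}$.
Near a point $p$ of this leg, lying over $\zeta_0\in\ell$, use the coordinates $v$ and $w'=\omega-\gamma$. Then $\OM'$ contains the polydisc $\D(\zeta_0;d)\times\D(it;t)$, while $Z_p=\D(\zeta_0;d)\times\{\im w'>0\}$. So \eqref{E:squeeze} and \eqref{E:transfer} bound
$\beta_{\OM'}(p;\partial_v)$ by an absolute constant. The length of the second leg is thus bounded by an absolute constant too.

We must check that \eqref{E:inner} and Step~3 apply throughout. Along every leg $\im\omega=O(\kappa J^{-2})$, and each leg changes $\re\omega$ by $O(\kappa J^{-2})$. Hence $|\omega|=O(\kappa)$ and $|g|=O(J)$ on the whole path, on the embedded copies of $Y'$,
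and on the polydiscs. For large $J$ all these sets lie in $\mathscr{F}$, and $\im\omega\leq\kappa/J$ on the path. We have proved that
\begin{equation}\label{E:chain}
d_{\OM'}(q_1,q_J)\leq C_2J .
\end{equation}

\noindent{\em Step 5. Reaching the chain.}
On the lift of $\D(b;d)$ about $b_1$, choose a holomorphic $\gamma$ with $\im\gamma=\kappa F$ and $\re\gamma(b_1)=0$. Use the chart
\[
(v,w')\longmapsto\iota\big(v,\ w'+\gamma(v)+J^{-2}g(v)\big),\qquad v\in\D(b;d),\ |w'|<\eta/4 .
\]
Its image lies in $E$ for large $J$. Its derivative and the inverse of its derivative are bounded independently of $J$. In this chart,
\[
\rho'=-\im w'+\kappa\big(\Xi-F(v)\big).
\]
The last term vanishes for $|w'|<c_0J^{-2}/2$ by \eqref{E:inner}, and it is $O(J^{-3})$ everywhere by \eqref{E:small}. Treating the cases $t<c_0J^{-2}/3$ and $t\geq c_0J^{-2}/3$ separately, we see that
\[
\D(b;d)\times\D(it;t/2)\subset\OM'\quad\text{for all }0<t\leq\eta/8 .
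\]
Hence $M_{\OM'}((b,it);\partial_{w'})\leq Ct^{-4}$. The point $(b,0)$ lies on $\partial\OM'$, so $\delta_{\OM'}(b,it)\leq Ct$.

We also have $K_{\OM'}\geq c_2\delta_{\OM'}^{-2}$ near the boundary. This is the standard consequence of the Ohsawa--Takegoshi theorem \cite{OT}, obtained by extending from the complex normal line. The constant is uniform because $\OM'\subset\B$ and the exterior
tangent balls have a fixed radius. It follows that $\beta_{\OM'}((b,it);\partial_{w'})\leq C/t$. The segment from $q_0:=(b,i\eta/8)$ to $q_1=(b,2iLt_1)$ therefore has length at most $C\log J$.

As $J\to\infty$, the point $q_0$ converges to a point of $\OM_\rho$. The domains $\OM'\subset\B$ eventually contain each compact subset of $\OM_\rho$. So $d_{\OM'}(p_0,q_0)\leq C$. Together with \eqref{E:chain}, this gives, for large $J$,
\[
d_{\OM'}(p_0,q_J)\leq C_2J+C\log J\leq2C_2J .
\]
On the other hand, $\delta_{\OM'}(q_J)\leq Ct_J\leq L^{-J}$ for large $J$. The Claim follows, with $p=q_J$ and $C_1=2C_2$.
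\medskip

\noindent{\em Step 6. Conclusion.}
Starting from $\rho^{(0)}:=\rho_0$, we apply the Claim repeatedly with larger and larger $L$. We obtain functions $\rho^{(\nu)}\geq\rho^{(\nu-1)}$ in $\cR$, defining domains $\OM_\nu$, and points $p_\nu\in\OM_\nu$ with $\delta_{\OM_\nu}(p_\nu)<1/(\nu+1)$. We also obtain a path
from $p_0$ to $p_\nu$ whose Bergman length in $\OM_\nu$ is less than $\nu^{-1}\log(1/\delta_{\OM_\nu}(p_\nu))$.

By Montel's theorem, there is a domain $G_\nu\Subset\OM_\nu$, containing this path, such that the same strict inequality holds for the length computed with $(M_{G_\nu}/K_{\OM_\nu})^{1/2}$. By \eqref{E:squeeze}, every domain $\OM$ with $G_\nu\subset\OM\subset\OM_\nu$ then satisfies
\begin{equation}\label{E:stable}
d_\OM(p_0,p_\nu)\leq\frac1\nu\log\frac{1}{\delta_{\OM_\nu}(p_\nu)}\leq\frac1\nu\log\frac{1}{\delta_\OM(p_\nu)}.
\end{equation}

At each stage we are free to make the perturbation as small as we wish in any $\smoo^k$ norm. We do this so that $\rho^{(\nu)}$ converges in $\smoo^\infty(\overline{\B})$ to a function $\rho_\infty$ that is negative on every $\overline{G}_\nu$. The limit is plurisubharmonic on $\B$, and
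$\|\rho_\infty-\rho_0\|_{\smoo^2(\B)}\leq\eps_0$. So $\OM:=\OM_{\rho_\infty}$ is a smoothly bounded pseudoconvex domain. It satisfies $G_\nu\subset\OM\subset\OM_\nu$ for all $\nu$. Now \eqref{E:stable} gives Part~(1).

The Bergman metric of $\OM$ is complete by \cite{DO}. By Zimmer's theorem \cite{Zim}, quoted in Section~\ref{S:intro}, the estimate \eqref{E:DO} holds for every complete K\"ahler metric on $\OM$ with Ricci curvature bounded below. This includes the K\"ahler--Einstein metric.
Part~(2) therefore follows from Part~(1). \qed

\begin{remark}\label{R:higher}
For $N\geq3$, consider
\[
\OM^N:=\{(Z,Z')\in\B\times\C^{N-2}:\rho_\infty(Z)+\mu(|Z'|^2)<0\}.
\]
This is a smoothly bounded pseudoconvex domain. It lies between the products of $\OM$ with two balls centered at $0\in\C^{N-2}$. By monotonicity of $K$ and $M$, its Bergman metric along $\OM\times\{0\}$ is at most a constant times $\beta_\OM$. So Part~(1) of
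Theorem~\ref{T:main} holds for $\OM^N$ and the points $(p_\nu,0)$. Thus \eqref{E:DO} holds for all smoothly bounded pseudoconvex domains in $\C^N$ if and only if $N=1$.
\end{remark}

\end{document}
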